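\documentclass[a4paper,11pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\bK}{\mathbf K}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\be}{\mathbf e}
\newcommand{\im}{\mathrm i}
\newcommand{\od}{\mathrm{od}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\csch}{csch}
\DeclareMathOperator{\Rad}{Rad}
\allowdisplaybreaks

\title{\bf Nonexistence of small envelope solitons\\ for gravity water waves in finite depth}
\author{Claude}
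\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that the envelope solitons of the nonlinear Schr\"odinger approximation do {\it not} persist as exact solutions of the gravity water waves equations in finite depth, for all carrier wave numbers $\kappa$ outside a set of isolated points. More generally, at the corresponding speeds there is no small localized wave that is time periodic in a moving frame and whose width is at most of the order of its inverse amplitude. The obstruction is a counter-propagating wave, forced with exponentially small intensity. We obtain its exact asymptotics, in terms of an analytic function $\cC(\kappa)$, and prove that
$\cC(\kappa)\sim-\frac89J_1(1)\kappa^2$ as $\kappa\to0^+$, where $J_1$ is a Bessel function. In this shallow-water limit the first order cancels by a conservation law, and the second order is computed from an explicit singular solution of the KdV equation.

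\tableofcontents

\section{Introduction}

The envelope soliton is the basic coherent structure associated with the modulational instability of Stokes waves. It is a localized group of oscillations that travels at the group velocity without spreading. Since Zakharov \cite{Z} and Hasimoto--Ono \cite{HO} it has been described by the soliton of the nonlinear Schr\"odinger equation (NLS). This equation is focusing when the product $\kappa$ of wave number and depth exceeds $\kappa_{\rm WB}\approx1.363$.

We normalize depth and gravity to $1$. Let $\eta$ be the elevation, $\varphi$ the velocity potential, and $w=\partial_x[\varphi(x,\eta(x))]$. The water waves equations are
\begin{equation}\label{WW}
\eta_t+q_x=0,\quad w_t+(\eta+H)_x=0,\qquad
q:=\int_{-1}^\eta\varphi_x\,dy,\quad
H:=\frac{w^2}2-\frac{(\eta_xw-q_x)^2}{2(1+\eta_x^2)} .
\end{equation}
Their dispersion relation is the odd function $\Omega(k):=k\sqrt{T(k)}$, where $T(k):=\tanh(k)/k$. We call {\it breather} of speed $c$ and frequency $\nu$ a smooth solution that, in the variables $(X,t)$ with $X:=x-ct$, is $2\pi/\nu$-periodic in $t$ and decays in $X$. An exact envelope soliton would be a breather, and one is led to the following

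\begin{itemize}
\item {\sc Question:} {\it Do the envelope solitons of NLS correspond to true breathers of \eqref{WW}?}
\end{itemize}

No finite order of perturbation theory detects an obstruction. Our first result gives a negative answer.

\begin{teo}\label{thm1}
There is a set $\mathcal E\subset(\kappa_{\rm WB},\infty)$, without accumulation points in this interval, with the following property. Let $\kappa_0\in(0,\infty)\setminus\mathcal E$, let $\nu_0>0$, and let $(M_s)_{s\ge0}$ be any constants. Then there is $\delta>0$ such that \eqref{WW} has no breather satisfying
\[
|c-\Omega'(\kappa_0)|+|\nu-\nu_0|<\delta,\qquad 0<\e:=\sup(|\eta|+|w|)<\delta,
\]
\begin{equation}\label{loc}
|\partial_{X,t}^\alpha(\eta,w)|\le M_s\,\e\,\langle\e X\rangle^{-s}\qquad\text{for all }s\text{ and }|\alpha|\le s .
\end{equation}
\end{teo}

Since $\Omega'$ maps $(0,\infty)$ onto $(0,1)$, this covers all subcritical speeds except isolated ones. We assume no symmetry, no analyticity and no slow modulation. Theorem \ref{thm2} below measures exactly by how much the soliton fails to exist.

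\smallskip
We now describe earlier work. The linear theory of modulational instability is well developed. Berti, Corsi, Maspero and Ventura \cite{BCMV} proved that small Stokes waves have arbitrarily many unstable isolas, and results at arbitrary amplitude, spectral and nonlinear, have since appeared \cite{A1,A2}. The NLS approximation is valid on its natural time scale \cite{TW,DSW}. Very long-lived wave groups are observed in simulations and experiments \cite{DZ,SCKO}, and breathers have been computed for unidirectional models \cite{DKZ,Si}. For the full equations, the construction of modulating pulses whose group and phase velocities differ is recorded as an open problem in \cite{HRS}. The nonexistence theorem \cite{IT} concerns steady waves in deep water.

Radiation beyond all orders was predicted by Segur--Kruskal \cite{SK} for the $\phi^4$ equation. Groves--Schneider \cite{GS} constructed pulses with exponentially small tails for quasilinear wave equations. For semilinear Klein--Gordon equations, Gomide--Guardia--Seara--Zeng \cite{GGSZ} proved that small single-bump breathers do not exist when a Stokes constant is nonzero, and that this holds for generic nonlinearities. For water waves, Sun \cite{Su} used exponentially small terms to exclude certain {\it steady} capillary-gravity solitary waves. We know of no previous result of this type for time dependent water waves.

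Two difficulties have to be overcome.
\begin{itemize}
\item[(1)] The equations are quasilinear and nonlocal, and a breather resonates with infinitely many linear waves. One must nevertheless determine a hypothetical solution up to an exponentially small error with the {\it sharp} exponent.
\item[(2)] The nonlinearity cannot be perturbed. One must prove that a specific Stokes constant, to which all orders of the expansion contribute, is not zero.
\end{itemize}

\subsection{Main result}

Set $u:=(T(D)^{-1}\eta,w)$, $D:=-\im\partial_x$, and $Q:=q-T(D)w$. We consider \eqref{WW} with a forcing term $f$:
\begin{equation}\label{forced}
u_t+\partial_x\big(\cA(D)u+N(u)\big)=\partial_xf,\qquad
\cA:=\begin{pmatrix}0&1\\T&0\end{pmatrix},\quad N:=(T^{-1}Q,\,H).
\end{equation}
Given $c\in(0,1)$, define $\kappa>0$ by $\Omega'(\kappa)=c$, and put
\[
\nu_\kappa:=\Omega(\kappa)-c\kappa>0,\qquad b:=-\tfrac12\Omega''(\kappa)>0,\qquad \be:=(1,\sqrt{T(\kappa)}).
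\]
For $\nu$ near $\nu_\kappa$ there is a unique $k_*\in(0,\kappa)$ with $ck_*+\Omega(k_*)=\nu$. The linear wave $e^{\im(k_*X+\nu t)}$ travels against the pulse and has the same period as the pulse in the moving frame. We parametrize $\nu\ge\nu_\kappa$ by $\e\ge0$:
\begin{equation}\label{param}
\xi:=\kappa+k_*,\qquad \nu=\nu_\kappa+b\,\xi^2\e^2,\qquad \sigma:=\frac\pi{2\e}.
\end{equation}
We expand functions of $(X,t)$ as
\begin{equation}\label{fourier}
f=\sum_ne^{\im n\theta}\int\hat f_n(\tau)e^{\im\tau Y}d\tau,\qquad \theta:=\kappa X-\nu t,\quad Y:=\xi X .
\end{equation}
The counter-propagating wave is the mode $(n,\tau)=(-1,1)$. The component of $f$ that excites it is
\[
\Rad f:=\ell\cdot\hat f_{-1}(1),\qquad \ell:=(\sqrt{T(k_*)},-1).
\]
Finally $\gamma(\kappa)$ denotes the cubic NLS coefficient, normalized in \eqref{gamma}, and $a^2:=2/\gamma$. By \cite{HO}, $\gamma(\kappa)>0$ exactly for $\kappa>\kappa_{\rm WB}$; we use this fact only to name the set $\{\gamma>0\}$.

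\begin{itemize}
\item {\bf Notation.} We set $\|f\|_s:=\max_{|\alpha|\le s}\sup\langle\e X\rangle^s|\partial_{X,t}^\alpha f|$. Along a sequence $\e\to0$, we write $f=\cO(\delta)$ if $\limsup\|f\|_s/\delta<\infty$ for every $s$.
\end{itemize}

\begin{teo}[\bf Radiation of the envelope soliton]\label{thm2}
There is a real analytic function $\cC$ on $\{\kappa>0:\gamma(\kappa)\ne0\}$, whose zeros are isolated, such that
\begin{equation}\label{limit}
\cC(\kappa)=-\tfrac89J_1(1)\,\kappa^2+o(\kappa^2)\qquad\text{as }\kappa\to0^+ ,
\end{equation}
and the following holds. Let $\e\to0^+$ and $\kappa\to\kappa_0$ with $\gamma(\kappa_0)>0$, and let $\nu$ be given by \eqref{param}.
\begin{itemize}
\item {\bf (Almost exact pulse)} Equation \eqref{forced} has a real, $2\pi/\nu$-periodic solution $u_a=\cO(\e)$ with forcing $f_a=\cO(\e^{1/2}e^{-\sigma})$, and uniformly
\[
u_a=2\kappa^2a\,\e\sech(\e Y)\cos\theta\;\be+o(\e).
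\]
\item {\bf (Unavoidable radiation)} Let $u=\cO(\e)$ be {\it any} real, $2\pi/\nu$-periodic solution of \eqref{forced} with $\liminf\e^{-1}\sup|u|>0$ and $f=\cO(\e^{1/2}e^{-\sigma})$. Then
\begin{equation}\label{rad}
|\Rad f|=\big(\kappa_0^4\,|a(\kappa_0)\,\cC(\kappa_0)|+o(1)\big)\,e^{-\pi/(2\e)} .
\end{equation}
\end{itemize}
\end{teo}

Some comments are in order.
\begin{enumerate}
\item {\bf Exceptional set.} It is $\mathcal E=\{\gamma>0,\ \cC=0\}$. We do not know whether it is empty. Infinite depth is not covered.
\item {\bf Localization.} Condition \eqref{loc} is the scaling in which dispersion and nonlinearity balance. We do not exclude solutions much wider than $1/\e$, such as two solitons far apart.
\item {\bf Sharpness.} By the first item of Theorem \ref{thm2}, the equations can be solved with an error $\cO(\e^{1/2}e^{-\sigma})$. By the second, if $\cC(\kappa_0)\neq0$, they cannot be solved with an error $\cO(\e^2e^{-\sigma})$.
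\end{enumerate}

\subsection{Ideas of proof}

{\bf (1) The sharp exponent.} The soliton has Fourier transform of size $e^{-\sigma|\tau|}$, and the first resonance lies at $|\tau|=1$. We solve the full equation for $|\tau|<1-O(\e)$ in a space with exactly this weight. As $\e\to0$ the convolutions become one-sided, and $e^{\sigma|\tau|}\hat u$ converges to the solution of a Volterra system, whose value at the resonance defines $\cC$. This is a rigorous form of the formal wavenumber-domain method of Akylas--Yang \cite{AY}. We never cross the resonance. We show instead that any solution is exponentially close to $u_a$, by a positive commutator estimate that treats all resonances at once. Such estimates for water waves go back to \cite{AIT}. Testing the equation with an approximate adjoint mode then gives \eqref{rad}.

\smallskip\noindent
{\bf (2) Non-degeneracy.} We borrow from \cite{BCMV} the strategy of proving analyticity in the depth and computing the shallow-water limit. Here this limit lies in the defocusing range, where there is no soliton. The Volterra system still makes sense there, with imaginary amplitude $a$, and it is connected to the focusing range through complex $\kappa$. At $\kappa=0$ it is solved by the KdV positon \cite{Ma}. As in \cite{BCMV} the first order vanishes. The exact conservation of momentum reduces the second order to a Bessel integral.

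\smallskip
Section \ref{s2} collects the structure of the equations. Section \ref{s3} constructs $u_a$ and $\cC$. Section \ref{s4} proves \eqref{rad} and excludes breathers when $\cC\ne0$. Section \ref{s5} proves \eqref{limit}.

\section{Modulating pulses of the water waves equations}\label{s2}

{\bf The nonlinearity.} Let $R:=\frac12\int_{-1}^\eta(\varphi_x^2-\varphi_y^2)\,dy$ and
\[
\mathcal D_j:=\Big\{e^{\im\vartheta}(k_1,\dots,k_j):\ |\vartheta|<\delta_0,\ \textstyle\sum_i|\mathrm{Im}\,k_i|<\delta_0\Big\}.
\]
The following lemma is proved in Appendix \ref{aA}.

\begin{lem}[\bf Structure of the nonlinearity]\label{lem:str}
There are $\delta_0,C>0$ such that:
\begin{itemize}
\item[i)] For small $u$ we have $N(u)=\sum_{j\ge2}N_j(u,\dots,u)$, where $N_j$ is a symmetric $j$-linear Fourier multiplier. Its symbol is real and even on $\bR^j$, holomorphic on $\mathcal D_j$, and bounded there by $C^j$. The same holds for $R$, and $R_x=q_xw-H\eta_x$.
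\item[ii)] If $\eta=\cO(\e)$, the operator $w\mapsto Q_x$ is smoothing. Its kernel and the derivatives of the kernel are bounded by $C_s\e\langle\e X\rangle^{-s}\langle X-X'\rangle^{-s}$ for every $s$.
\item[iii)] Give weight $2$ to $\eta,w$ and weight $1$ to $\partial_x$. Up to terms of weight at least $8$,
\[
Q=\eta w+(\eta w_x)_x,\qquad H=\tfrac12w^2-\tfrac12w_x^2,\qquad R=\tfrac12(1+\eta)w^2+\tfrac13ww_{xx}-\tfrac16w_x^2 .
\]
\end{itemize}
\end{lem}

By item i), solutions of \eqref{WW} satisfy the conservation law
\begin{equation}\label{mom}
(\eta w)_t+\big(\tfrac12\eta^2+\eta H+R\big)_x=0 .
\end{equation}
Moreover $N_j$ has norm at most $C^j$ in the Wiener algebra $|f|_W:=\sum_n\int|\hat f_n|\,d\tau$, also with submultiplicative weights. We use the following rules without further mention.
\begin{itemize}
\item Multipliers in $(n,k)$ that are smooth in $k$, with polynomially bounded derivatives, preserve $\cO(\delta)$.
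\item If $u,u'=\cO(\e)$ and $u-u'=\cO(\delta)$, the terms of degree at least $j$ in $N(u)-N(u')$ sum to $\cO(\e^{j-1}\delta)$. For each $s$ there is $s'$ with
$\|N(u)-N(u')-N'(u')(u-u')\|_s\lesssim\e^{-1}\|u-u'\|_{s'}^2$.
\end{itemize}
For the second rule, the symbol of $N_j$ divided by $\prod(1+k_i^2)$ has an exponentially decaying kernel, which handles finitely many $j$. The tail of the series is estimated in Wiener norms with weights and $\e$-scaled derivatives of $\hat f$. By Plancherel these norms are $\lesssim\e^{-1/2}\|f\|_{s'}$.

\medskip\noindent
{\bf The linear resonances.} The mode $(n,\tau)$ in \eqref{fourier} has wave number and laboratory frequency
\[
k=n\kappa+\xi\tau,\qquad\omega=ck+n\nu .
\]
Equation \eqref{forced} becomes $(\omega-k\cA)\hat u=k(\widehat{N(u)}-\hat f)$. With the projectors $\Pi_\pm:=\frac12(1\pm\cA/\sqrt T)$, set
\begin{equation}\label{K}
K:=k(\omega-k\cA)^{-1}=\frac{k(\omega+k\cA)}{\omega^2-\Omega^2}=\frac{k\,\Pi_+}{\omega-\Omega}+\frac{k\,\Pi_-}{\omega+\Omega}.
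\end{equation}
To include the shallow-water limit we rescale:
\[
\hat u=\kappa^2U,\qquad \bK:=\kappa^2K,\qquad \bN(U):=\kappa^{-4}N(\kappa^2U).
\]
All estimates of Section \ref{s3} are uniform in each of three regimes:
\begin{itemize}
\item[(I)] $\e>0$ is small and $\kappa$ lies in a compact subset of $(0,\infty)$;
\item[(II)] $\e=0$ and $\kappa$ lies in a compact subset of a thin connected complex neighborhood $\mathcal U$ of $(0,\infty)$;
\item[(III)] $\e=0$ and $0\le\kappa\le\kappa_1$, with $\kappa_1$ small.
\end{itemize}
We put
\[
\rho:=\sqrt{\e^2+\tau^2},\qquad d:=\max(1-|\tau|,\e),\qquad I:=(-1+\e,1-\e),\qquad \mathsf K:=\frac{\kappa^3\Pi_+(\kappa)}{b\,\xi^2}\Big|_{\e=0}.
\]

\begin{lem}[\bf The first resonance]\label{lem:res}
Let $\tau\in I$. For $n\ne\pm1$, the matrices $\bK_n(\tau)$ and their derivatives in $\tau$ and $\e^2$ are bounded uniformly in $n$. For $n=\pm1$,
\[
\bK_n=\rho^{-2}(\mathsf K+\bK'_n+\bK_n''),\qquad \bK_n'\text{ odd in }\tau,\qquad|\bK_n'|\lesssim\rho,\qquad|\bK_n''|\lesssim\rho^2/d .
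\]
In regime (I) the same bounds hold after applying $(\e\partial_\tau)^s$. Moreover, for some $r_1>0$, the only zero of $\omega^2-\Omega^2$ with $|\tau-1|\le r_1$ is the simple zero $(n,\tau)=(-1,1)$. At $\kappa=0$,
\begin{equation}\label{K0}
\bK_n(\tau)=\frac{6(n+\tau)}{(n+\tau)^3-n-3\tau}\,\Pi_+(0),\qquad\bN(U)=(U^{(1)}U^{(2)},\tfrac12U^{(2)}U^{(2)}),
\end{equation}
where $U^{(1)},U^{(2)}$ are the components of $U$ and products are convolutions.
\end{lem}

The proof is in Appendix \ref{aB}.

\medskip\noindent
{\bf The NLS soliton.} Let $\bN_j^0$ and $\bK_n^0$ be obtained by setting all the variables $\tau_i$ and $\e$ to zero in the symbols. Split $U=U_\od+U_\ev$ into odd and even harmonics $n$. The {\it frozen system} is
\begin{equation}\label{frozen}
U_\ev=\bK^0\bN_2^0(U_\od,U_\od),\qquad
U_{\pm1}=\rho^{-2}\mathsf K\big[2\bN_2^0(U_\od,U_\ev)+\bN_3^0(U_\od,U_\od,U_\od)\big]_{\pm1},
\end{equation}
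with $U_n=0$ for the other odd $n$. The range of $\mathsf K$ is spanned by $\be$. Writing $U_1=\hat A\,\be$ and eliminating $U_\ev$ gives
\begin{equation}\label{gamma}
\e^2A-A_{YY}=\gamma(\kappa)|A|^2A ,
\end{equation}
which defines the function $\gamma$, holomorphic on $\mathcal U$.

At $\kappa=0$, \eqref{K0} gives $\mathsf K=2\Pi_+$, the mean flow $-3|A|^2$ and the second harmonic $\frac32A^2$. Hence $\gamma(0)=-\frac92$. In particular the zeros of $\gamma$ are isolated, and from now on we stay away from them in (I)--(III).

The soliton $A=a\e\sech(\e Y)$ gives a solution $U^0$ of \eqref{frozen}, even in $\tau$, with
\[
U^0_{\pm1}=aS\be,\qquad S(\tau):=\frac1{2\cosh\sigma\tau},\qquad S*S=\frac\tau{2\sinh\sigma\tau}.
\]
Its harmonics $0,\pm2$ are multiples of $S*S$. We recall the classical fact that, in $L^2(\bR)$, the kernels of $-\partial^2+1-6\sech^2$ and $-\partial^2+1-2\sech^2$ are spanned by $\sech'$ and $\sech$ respectively.

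\section{The pulse beyond all orders}\label{s3}

Fix an even cut-off $\chi(\tau)$, equal to $1$ for $|\tau|\le1-3\e$ and to $0$ for $|\tau|\ge1-2\e$, with $|\partial^s\chi|\lesssim\e^{-s}$. We shall solve
\begin{equation}\label{trunc}
U=\bK\,\bN(\chi U)\quad\text{on }I,\qquad U_{-n}(-\tau)=U_n(\tau).
\end{equation}
In terms of $e^{\sigma|\tau|}U$, a convolution over $\tau_1+\dots+\tau_j=\tau$ carries the factor $e^{-\sigma E}$, where
\[
E:=\textstyle\sum_i|\tau_i|-|\tau|\ge0 .
\]
{\bf Convention for $\e=0$.} In this case $U$ stands for $e^{\sigma|\tau|}U$, the factor $e^{-\sigma E}$ is replaced by the indicator of $\{E=0\}$, and $\chi=S=1$. Thus \eqref{trunc} becomes a Volterra system on $0<\tau<1$. In regime (II), its wave numbers lie in $\mathcal D_j$, because $\sum|\tau_i|\le1$ and $\xi/\kappa$ is almost real.

\subsection{Convolution estimates}

Let $L$ be large, and let $\e$ be small depending on $L$. The constants below do not depend on $L$. Set
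\[
G(s):=e^s(1+s/2)^{-2},\qquad\mu(\tau):=e^{-\sigma|\tau|}G(L|\tau|),\qquad\rho_L:=\min(\rho,1/L).
\]
The function $G$ is increasing on $[0,\infty)$. Let $\varpi_n:=\mu/d$ for odd $n$ and $\varpi_n:=\mu\rho/\sqrt d$ for even $n$, and define
\[
[U]_\alpha:=\sum_ne^{|n|}\sup_I\frac{|U_n|+\e|\partial_\tau U_n|}{\rho^\alpha\varpi_n}.
\]

\begin{lem}\label{lem:conv}
Let each of $U^1,\dots,U^j$, $j\ge2$, have harmonics of a single parity, and let $j_0$ of them be even. Let $\alpha=\sum\alpha_i\le5$ with $\alpha_i\geq0$, and let $\beta\in\{0,1,2\}$. Let $F$ be a $j$-linear expression in the $\chi U^i$, whose symbol and its derivatives $\e\partial_{\tau_i}$ are bounded by $C_0^j(\e+\sum|\tau_i|)^\beta$. Then
\[
|F_n|+\e|\partial_\tau F_n|\le y_n\,\mu\,\Xi,\qquad \sum e^{|n|}y_n\le C^j\prod[U^i]_{\alpha_i},
\]
where
\[
\Xi=\begin{cases}
\rho^{\alpha+\beta+\min(j_0,4)}\,\rho_L^{\min(j-1,4)}\,L^{-(j-5)_+}&|\tau|\le\frac12,\\
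L^{-(j-1)/2}&\frac12\le|\tau|\le1,\ n\text{ odd},\\
L^{-(j-1)/2}d^{-1/2}&\frac12\le|\tau|\le1,\ n\text{ even},\\
L^{-(j-1)/2}\e^{-1/2}e^{\sigma(|\tau|-1)/2}&|\tau|\ge1 .
\end{cases}
\]
\end{lem}

\begin{proof}
The derivative $\partial_\tau$ can be placed on any one variable $\tau_i$, so it suffices to bound $F_n$. Let $\mu':=e^{-\sigma|\tau|/2}G(L|\tau|)$. For $0\le i\le3$ we have
\begin{equation}\label{basic}
(\rho_L^i\mu')*\mu'\lesssim\rho_L^{i+1}\mu',\qquad(\rho^{-1/2}\mu')*\mu'\lesssim L^{-1/2}\mu' .
\end{equation}
For frequencies of equal sign this follows from $G(s)G(s')\lesssim G(s+s')(1+\min(s,s'))^{-2}$. For opposite signs, with smaller modulus $s$, the integrand gains $e^{-(\sigma-2L)s}$, which confines $s$ to a length $\e\lesssim\rho_L$.

Let $\tau_1$ be the frequency of largest modulus, and put $E_1:=\sum|\tau_i|-\min(|\tau|,1)$. We use three inequalities.
\begin{itemize}
\item[(a)] For $|\tau|\le1$, both $\rho(\tau_i)$ and $\sum|\tau_i|$ are at most $\rho(\tau)(1+E/\e)$.
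\item[(b)] $\prod_{i\ge2}d(\tau_i)^{-1}\le4^je^{\sigma E_1/4}$. Indeed, if $m\ge1$ of these $|\tau_i|$ exceed $3/4$, then $E_1\ge m/2$.
\item[(c)] $2d(\tau_1)(1+E_1/\e)\ge\max(d(\tau),\rho(\tau_i))$ for $i\ge2$. Indeed $d(\tau_1)\ge\e$ and
$d(\tau_1)+E_1=(1-|\tau|)_++\sum_{i\ge2}|\tau_i|$.
\end{itemize}
The factor $e^{\sigma E_1/4}$, times a bounded power of $1+E_1/\e$, is $\lesssim e^{\sigma E_1/2}$. Also $e^{\sigma E/2}\prod\mu(\tau_i)=e^{-\sigma|\tau|/2}\prod\mu'(\tau_i)$. So we may drop these factors and apply \eqref{basic}.

For $|\tau|\le\frac12$, (c) bounds $1/d(\tau_1)$, and (a) gives the claim. For $|\tau|\ge\frac12$ we distinguish the following cases, using (c).
\begin{itemize}
\item If the first factor is even, we use $d(\tau_1)^{-1/2}\lesssim\rho(\tau_2)^{-1/2}$.
\item If it is odd and either $n$ is even or $|\tau|\ge1$, we use $d(\tau_1)^{-1}\lesssim d(\tau)^{-1/2}\rho(\tau_2)^{-1/2}$.
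\item If it is odd, $n$ is odd and $j\ge3$, we use $d(\tau_1)^{-1}\lesssim\rho(\tau_2)^{-1/2}\rho(\tau_3)^{-1/2}$.
\item If it is odd, $n$ is odd and $j=2$, the second factor is even, and its weight $\rho(\tau_2)$ cancels $d(\tau_1)^{-1}$.
\end{itemize}
In every case each convolution gains $L^{-1/2}$.
\end{proof}

\subsection{Solution up to the first resonance}

Write $U=U^0+W$. Split $W=W^s+W^a$ into its even and odd parts in $\tau$, and set
\[
\|W\|_\cX:=[W^s]_{3/2}+[W^a]_{3/4}.
\]
The two exponents are chosen to avoid the growth $|\tau|^1$ generated by complex translations of the soliton, and the growth $|\tau|^0$ generated by complex phase shifts. Let $\bT W$ be the differential at $U^0$ of the right-hand side of \eqref{frozen}, applied to $\chi W$. It preserves parity in $\tau$, and it is bounded on $\cX$ by Lemma \ref{lem:conv}.

Consider a convergent sequence of parameters $(\kappa,\e)$; the limit may have $\e=0$, and in regime (III) it may have $\kappa=0$. We call a corresponding sequence of functions {\it convergent} if it is bounded in the relevant norm and $e^{\sigma|\tau|}U_n(\tau)$ converges for every $n$ and $0<|\tau|<1$. The proof of Lemma \ref{lem:conv} provides integrable majorants. By dominated convergence, the multilinear operations above therefore preserve convergence. For odd $n$ this includes the value at $\tau=1$.

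\begin{lem}\label{lem:lin}
The operator $1-\bT$ has a uniformly bounded inverse on $\cX$, which preserves convergence.
\end{lem}

\begin{proof}
The system $W-\bT W=F$ is triangular. It gives $W_n=F_n$ for odd $|n|\ge3$ and $W_1=F_1+g\,\be$, and it expresses $W_\ev$ through $W_\od$ and $F$. After substitution, since $a^2\gamma=2$,
\[
g^s=T_6g^s+\dots,\qquad g^a=T_2g^a+\dots,\qquad T_\lambda g:=\lambda\rho^{-2}(S*S)*(\chi g).
\]
The dots denote bounded linear expressions in $F$, plus an operator of norm $O(L^{-1/2})$ acting on $g$. The latter comes from the cut-off on $W_\ev$. For $|\tau|\le\frac12$ this cut-off acts only where $E\ge\frac14$, and for $|\tau|\ge\frac12$ Lemma \ref{lem:conv} gives the factor $L^{-1/2}$. It remains to invert $1-T_\lambda$ on even functions for $(\lambda,\alpha)=(6,\frac32)$, and on odd functions for $(\lambda,\alpha)=(2,\frac34)$. We may work in the norm $\sup|g|/(\rho^\alpha\varpi_1)$, since a derivative of $T_\lambda g$ can be placed on the kernel.

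We have $S*S\le(|\tau|+\e)e^{-\sigma|\tau|}$, and $e^{\sigma|\tau|}\varpi_1$ increases with $|\tau|$. Hence, for $|\tau|\ge p_0\e$ and $g$ of norm one,
\begin{equation}\label{euler}
\frac{|T_\lambda g(\tau)|}{\rho^\alpha\varpi_1}\le\lambda\int_0^1(1-s)s^\alpha ds+O(1/p_0)=\frac\lambda{(\alpha+1)(\alpha+2)}+O(1/p_0).
\end{equation}
The fraction equals $24/35$ and $32/77$ in the two cases. For $\e=0$ this already gives the inverse.

For $\e>0$, fix $p_0$ so that \eqref{euler} is at most $\frac34$. Suppose that there are $g$ of norm one with $(1-T_\lambda)g\to0$ as $L\e\to0$. By \eqref{euler} their weighted size stays bounded below somewhere in $|\tau|\le p_0\e$. By Arzel\`a--Ascoli, the functions $\e^{-\alpha}g(\e p)$ converge locally uniformly along a subsequence. The limit is nonzero and exponentially decaying, and it is the Fourier transform of an element of the kernel of $-\partial^2+1-\lambda\sech^2$. Its parity is the wrong one, a contradiction. So $1-T_\lambda$ is uniformly bounded below, and it is invertible because $T_\lambda$ is compact.

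Finally let the right-hand sides converge, with limit parameter $\e=0$. Let $\Delta(\tau)$ be the pointwise upper limit of the distance of $e^{\sigma|\tau|}g$ from the limit solution. Fatou's lemma gives $\Delta\le T_\lambda\Delta$, where $T_\lambda$ is now the positive contraction for $\e=0$. So $\Delta=0$.
\end{proof}

\begin{prop}\label{prop:fix}
There is $\delta_1>0$ such that, for $L$ large and $\e$ small, \eqref{trunc} has a unique solution with $\|U-U^0\|_\cX\le\delta_1$. The solutions are convergent as $\e\to0$ and as $\kappa\to0$. In regime (II) they are holomorphic in $\kappa$.
\end{prop}

\begin{proof}
Write \eqref{trunc} as $W=\bT W+\mathcal R(W)$. We claim that, for $\|W\|_\cX\le\delta\le1$,
\begin{equation}\label{Rest}
\|\mathcal R(0)\|_\cX\lesssim L^{-1/4},\qquad\mathrm{Lip}\,\mathcal R\lesssim L^{-1/4}+\delta .
\end{equation}
For $|\tau|\ge\frac12$, every nonlinear term has size and Lipschitz constant $O(L^{-1/2})$ by Lemmata \ref{lem:res} and \ref{lem:conv}. So does $U^0$, because of the factor $G(L|\tau|)$ in the weight.

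Let $|\tau|\le\frac12$. Cut-offs now produce only exponentially small errors. Measure sizes relative to $\varpi_n$, and call $j-1+j_0$ the order of a term. It is congruent to $n-1$ modulo $2$. The frozen system consists exactly of the terms of order $2$ for $n=\pm1$ and of order $1$ for even $n$. All the other terms have relative size at most $C^jL^{-(j-5)_+}\rho\rho_L$, and $\rho\rho_L\le\rho^{3/2}L^{-1/2}$.

In the finitely many remaining terms, expand the symbols and $\bK$ around their frozen values. By Lemmata \ref{lem:str} and \ref{lem:res}, each variation is the sum of a part of relative size $\rho$, odd under $(\tau_i)\mapsto(-\tau_i)$, and a part of relative size $\rho^2$. Lemma \ref{lem:conv} also gives every term an extra factor $\rho_L/\rho$. The contributions to $\mathcal R$ are:
\begin{itemize}
\item One odd variation and no factor $W$. The output is odd in $\tau$, of relative size $\rho_L\le\rho^{3/4}L^{-1/4}$.
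\item A second-order variation, two variations, or one variation and at least one factor $W$. The relative size is $\lesssim\rho^{3/4}\rho_L\le\rho^{3/2}L^{-1/4}$.
\item No variation and at least two factors $W$. The relative size is $\lesssim\rho^{3/2}\delta^2$.
\end{itemize}
Multilinearity gives the Lipschitz bounds, and \eqref{Rest} follows.

Hence $(1-\bT)^{-1}\mathcal R$ is a uniform contraction of a small ball. Each Picard iterate is convergent by Lemma \ref{lem:lin}, and holomorphic in regime (II). These properties pass to the fixed point.
\end{proof}

For $\e=0$ the norms decrease as $L$ grows, so the solution does not depend on $L$. We define
\begin{equation}\label{Cdef}
\cC(\kappa):=a^{-1}\,\ell\cdot\bN(U)_{-1}(1)\qquad(\e=0).
\end{equation}
Changing $a$ into $-a$ changes $U_n$ into $(-1)^nU_n$. Thus $\cC$ is single valued and holomorphic on the {\it connected} set $\mathcal U\setminus\{\gamma=0\}$. By the same symmetry and complex conjugation, it is real for real $\kappa$.

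\medskip\noindent
{\bf The almost exact pulse.} In regime (I) with $\gamma>0$ the solution $U$ is real. Fix $L$ and define $\hat u_a:=\kappa^2\chi U$. Then $u_a$ is a real solution of \eqref{forced} with
\[
\hat f_a=(1-\chi)\widehat{N(u_a)} .
\]
All the norms $[(\e\partial_\tau)^sU]_0$ are bounded. This follows by induction from \eqref{trunc} and Lemma \ref{lem:conv}: for $s\ge2$ we distribute the derivatives over two variables $\tau_i$, so that no factor receives more than $s-1$. Consequently:
\begin{itemize}
\item[(P1)] The odd and even parts of $u_a$ have the form $\e F(\e Y,\theta)$ and $\e^2F(\e Y,\theta)$ respectively, with $F$ bounded in the Schwartz class. Moreover $\sum e^{|n|}\int e^{\sigma|\tau|/2}|\hat u_{a,n}|\,d\tau\lesssim\e$, and $\hat u_a-\kappa^2U^0$ is $o(\e)$ in $|\cdot|_W$.
\item[(P2)] $f_a=\cO(\e^{1/2}e^{-\sigma})$. Indeed $\hat f_a$ is supported in $|\tau|\ge1-3\e$, where it is $\lesssim\e^{-1/2}e^{-\sigma}e^{-\sigma(|\tau|-1)/4}$ together with its $\e\partial_\tau$ derivatives.
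\item[(P3)] $\Rad f_a=\big(\kappa_0^4a(\kappa_0)\cC(\kappa_0)+o(1)\big)e^{-\sigma}$, by the convergence in Proposition \ref{prop:fix}.
\end{itemize}
This proves the first item of Theorem \ref{thm2}.

\section{Rigidity of small pulses}\label{s4}

Throughout this section, $u$ is a sequence of real solutions of \eqref{forced}, with speed $c\to\Omega'(\kappa_0)$ and frequency $\nu^\flat\to\nu_0>0$, such that
\[
u=\cO(\e),\qquad\liminf\e^{-1}\sup|u|>0,\qquad f=\cO(\e^\infty).
\]
We do not yet assume \eqref{param}, and we pass to subsequences freely.

If $\nu_{\kappa_0}=n_0\nu_0$ for an integer $n_0$, we call the sequence {\it critical}. We then set $\nu:=n_0\nu^\flat$, so that the harmonics $n$ range over $\bZ/n_0$, and we call the integer harmonics {\it principal}. Otherwise we set $\nu:=\nu^\flat$, and only $n=0$ is principal.

\subsection{Concentration on the soliton}

Let $\chi_0$ be an even cut-off, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Let $\chi_r$ be the multiplier $\chi_0((k-n\kappa)/r)$ on principal harmonics, and $0$ on the others.

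\begin{lem}[\bf Slow modulation]\label{lem:conc}
For every $r>0$ we have $(1-\chi_r)u=\cO(\e^\infty)$.
\end{lem}

\begin{proof}
Fix $k_0>0$ small, and for $\delta$ much smaller let
\[
\Gamma:=\Gamma_++\Gamma_-,\qquad\Gamma_\pm:=\chi_0\big((\omega\mp\Omega)/\delta\big)\big(1-\mathbf 1_{n=0}\,\chi_0(k/k_0)\big).
\]
The multiplier $(1-\Gamma)K$ preserves $\cO(\cdot)$, since $K=(c-\cA)^{-1}$ is smooth near $(n,k)=(0,0)$. In particular $(1-\Gamma)u=\cO(\e^2)$.

On the support of $\Gamma$ we have $|k|\ge k_0/2$. By strict concavity, $\Omega(k_1)+\Omega(k_2)-\Omega(k_1+k_2)$ is bounded below for $k_1,k_2\ge k_0/2$. So there are no three-wave resonances, and for small $\delta$
\begin{equation}\label{nonres}
\Gamma N_2(\Gamma\,\cdot\,,\Gamma\,\cdot\,)=0 .
\end{equation}

Suppose that $(1-\chi_r)u=\cO(\e^\alpha)$ for all $r$, as is true for $\alpha=1$. Given $r$, take $r'\ll r$ and split $u=u_l+u_h$ with $u_l=\chi_{r'}u$. Only terms of degree at least $r/(2r')$ contribute to $(1-\chi_r)N(u_l)$. Hence
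\[
(1-\chi_r)N(u)=(1-\chi_r)N_2(u+u_l,u_h)+\cO(\e^{\alpha+2})=\cO(\e^{\alpha+1}).
\]
It follows that $(1-\Gamma)(1-\chi_r)u=\cO(\e^{\alpha+1})$ for all $r$. We can therefore replace both arguments of $N_2$ by their images under $\Gamma$, with an error $\cO(\e^{\alpha+2})$. By \eqref{nonres}, $\Gamma(1-\chi_r)N(u)=\cO(\e^{\alpha+2})$.

Thus $z:=\Gamma_\pm(1-\chi_r)\Pi_\pm u$ solves $\lambda\hat z=\hat h$, with $\lambda:=\omega\mp\Omega$ and $h=\cO(\e^{\alpha+2})$. For $\delta$ small depending on $r$, $|\partial_k\lambda|$ is bounded below on the support of $\hat z$. Indeed $\partial_k\lambda$ can be small only for $\lambda=\omega-\Omega$ near $k=\pm\kappa$, and there $\lambda$ is small only if the sequence is critical and $n=\pm1$.

Differentiate $\lambda\hat z=\hat h$ $j+1$ times in $k$, and take the real scalar product with $\mathrm{sgn}(\partial_k\lambda)\partial_k^j\hat z$. After integration by parts the leading term is $(j+\frac12)\int|\partial_k\lambda||\partial_k^j\hat z|^2$. By induction on $j$, harmonic by harmonic,
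\[
\|\langle\e X\rangle^jz_n\|_{L^2}\lesssim\e^{-1}\|\langle\e X\rangle^{j+1}h_n\|_{L^2}.
\]
Since $|k|\lesssim\langle n\rangle$ on the support, this gives $z=\cO(\e^{\alpha+1/2})$. So $\alpha$ can be increased by $\frac12$, and we iterate.
\end{proof}

\begin{lem}[\bf Soliton profile]\label{lem:nls}
The sequence is critical, $\gamma(\kappa_0)>0$, and $(\nu-\nu_\kappa)/\e^2$ has a positive finite limit. If $\e$ is redefined by \eqref{param}, then after a translation in $X$ and $t$ we have $|u-u_a|_W=o(\e)$.
\end{lem}

\begin{proof}
For small $r$, $K$ is regular on the support of $\chi_r$, except for its $\Pi_+$ part at $n=\pm1$ in the critical case. If the sequence is not critical, Lemma \ref{lem:conc} gives $u=\cO(\e^2)$, which is excluded.

In the critical case, let $\kappa^2A(X)e^{\im\theta}$ be the first component of the harmonic $n=1$ of $\chi_r\Pi_+u$. Everything else in $u$, apart from the conjugate harmonic, is $\cO(\e^2)$. Hence the harmonic $1$ of $N(u)$ is $\cO(\e^3)$. The function $\tilde A(Z):=\e^{-1}A(Z/\e)$ therefore solves
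\[
s_\e(p)\,\widehat{\tilde A}(p)=\hat h(p),\qquad
s_\e(p):=\e^{-2}\big(\nu+c(\kappa+\e p)-\Omega(\kappa+\e p)\big)=\frac{\nu-\nu_\kappa}{\e^2}+bp^2(1+O(\e p)),
\]
on $|p|\le r/\e$. Here $h$ and $\langle Z\rangle\tilde A$ are bounded in $L^2$.

If $|\nu-\nu_\kappa|/\e^2\to\infty$, then $\min(1,|s_\e|^{-1})\to0$ in $L^2$. By Cauchy--Schwarz $\widehat{\tilde A}\to0$ in $L^1$, so $\sup|u|=o(\e)$, which is excluded. Hence $(\nu-\nu_\kappa)/\e^2\to\Delta\in\bR$.

Then $\tilde A$ is bounded in $H^2$, and $\widehat{\tilde A}$ converges in $L^1\cap L^2$. In the limit all symbols are frozen, and by the definition of $\gamma$ the nonzero limit solves
\[
\Delta\tilde A-b\tilde A''=b\xi^2\gamma|\tilde A|^2\tilde A .
\]
This equation has a nonzero $H^2$ solution only if $\Delta>0$ and $\gamma>0$. That solution is the soliton, up to phase and translation. We conclude by (P1).
\end{proof}

From now on \eqref{param} holds. Let $P$ be the restriction to $n\in\bZ$, $|\tau|\le\frac14$, and set $v:=u-u_a$. A further translation by $o(1)$ in $\theta$ and $\e Y$, given by the implicit function theorem, achieves
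\begin{equation}\label{orth}
\mathrm{Im}\int_{|\tau|\le1/4}\be\cdot\hat v_1\,S\,d\tau=\mathrm{Im}\int_{|\tau|\le1/4}\be\cdot\hat v_1\,\tau S\,d\tau=0 .
\end{equation}

\begin{lem}\label{lem:low}
Let $F:=PK\big[N(u)-N(Pu)-f-N(u_a)+N(Pu_a)+f_a\big]$. Then $|Pv|_W\lesssim\e^{-1}|F|_W$. In particular $v=\cO(\e^\infty)$.
\end{lem}

\begin{proof}
The function $V:=Pv$ solves $V=PK[N(Pu)-N(Pu_a)]+F$. In the Wiener norm, the odd parts of $Pu$ and $Pu_a$ are $O(\e)$, and their even parts are $O(\e^2)$. Hence
\[
|V_\ev|_W\lesssim\e|V_\od|_W+|F|_W,\qquad\sum_{n\text{ odd},\,|n|\ge3}|V_n|_W\lesssim\e^2|V_\od|_W+|F|_W .
\]
Insert the equation for $V_\ev$ in the one for $V_1$, where $|K_1|\lesssim\rho^{-2}$. The leading terms are linear in $V_{\pm1}$ and quadratic in the soliton. Freezing their symbols costs $o(1)|V_\od|_W$, because the soliton is concentrated on $|\tau|\lesssim\e$ and $\e^2|\tau|\rho^{-2}\le\e$. We obtain
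\[
|(1-\mathcal T)V_1|_W\le o(1)|V_1|_W+C\e^{-1}|F|_W ,
\]
where $\mathcal T$ is the linearization of the cubic map in \eqref{frozen} at the soliton.

In the variable $p=\tau/\e$, $\mathcal T$ is a compact real-linear operator on $L^1(\bR)$, independent of $\e$ and continuous in $\kappa$. The kernel of $1-\mathcal T$ is spanned by $\im S\be$ and $\im\tau S\be$, which \eqref{orth} removes. This proves the estimate.

By Lemma \ref{lem:conc} and (P1), $|F|_W=O(\e^\infty)$ and $(1-\chi_r)v=\cO(\e^\infty)$. Interpolation with $v=\cO(\e)$ gives the last claim.
\end{proof}

\subsection{Exponential closeness}

Assume now that $f=\cO(\e^{1/2}e^{-\sigma})$. The difference $v$ solves
\begin{equation}\label{lineq}
\mathcal Lv:=(\omega-k\cA)v-DN'(u_a)v=Dg,\qquad g:=f_a-f+\big[N(u)-N(u_a)-N'(u_a)v\big].
\end{equation}
We denote by $\Theta$ any quantity of the form
\[
\Theta=\e^{-C}\big(e^{-\sigma}+e^{-\sigma/32}\|v\|_s+\|v\|_s^2\big)
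\]
with fixed $C$ and $s$. Any fixed norm of $g$ is $\lesssim\Theta$.

\begin{lem}[\bf Low frequencies]\label{lem:low2}
$|Pv|_W\lesssim\Theta$.
\end{lem}

\begin{proof}
Let $\phi(\tau)\in[0,\frac1{16}]$ be $1$-Lipschitz, equal to $\frac1{16}$ for $\frac3{16}\le|\tau|\le\frac7{16}$, and zero outside $\frac18\le|\tau|\le\frac12$. We work on integer harmonics, where $K$ is bounded on the support of $\phi$. By (P1), $N'(u_a)$ has norm $O(\e)$ in the Wiener norm with weight $e^{\sigma\phi/2}$. Hence \eqref{lineq} gives
\[
|e^{\sigma\phi/2}v|_W\le|v|_W+C\e\,|e^{\sigma\phi/2}v|_W+Ce^{\sigma/32}|g|_W .
\]
So the part of $v$ in $\frac3{16}\le|\tau|\le\frac7{16}$ is $\lesssim\Theta$.

Up to terms $\lesssim\Theta$, the function $F$ of Lemma \ref{lem:low} equals $PKN'(u_a)(1-P)v$. The frequencies $\frac14<|\tau|\le\frac7{16}$ of $v$ have just been estimated. Those with $|\tau|>\frac7{16}$ gain $e^{-3\sigma/32}$ by (P1), and the non-integer harmonics do not contribute. We conclude by Lemma \ref{lem:low}.
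\end{proof}

For the other frequencies we use the quasilinear structure. Let $(V,B)$ now denote the surface velocity $(\varphi_x,\varphi_y)$ of $u_a$, and let $\mathfrak a:=1+B_t+VB_x$. Then $V$, $B$ and $\mathfrak a-1$ are $\cO(\e)$. Put
\[
\zeta:=Tv^{(1)},\qquad p:=v^{(2)}-(B\zeta)_x .
\]
The shape derivative formula \cite{La} states that the variation of $q_x$ is $(q[\eta_a]p+V\zeta)_x$, where $q[\eta_a]$ is the linear map $w\mapsto q$ at the surface of $u_a$. It turns \eqref{lineq} into
\[
\zeta_t+(V\zeta+q[\eta_a]p)_x=h_1,\qquad p_t+(Vp+\mathfrak a\zeta)_x=h_2,
\]
with $h_1=-(Tg^{(1)})_x$ and $h_2=-(g^{(2)}+Bh_1)_x$. This computation does not require $u_a$ to be an exact solution. Finally let
\[
z_\pm:=\sqrt{\mathfrak a}\,\zeta\pm T^{1/2}p,\qquad\beta(X):=\e\langle\e X\rangle^{-2},\qquad\mathcal Z:=\|\beta^{1/2}z\| ,
\]
where $\|\cdot\|$ is the $L^2$ norm over $X\in\bR$ and one period in $t$.

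\begin{lem}[\bf Positive commutator estimate]\label{lem:mor}
$\mathcal Z\lesssim\Theta$.
\end{lem}

\begin{proof}
We say that an operator $\mathsf R$ is $O(\beta)$ if $\beta^{-1/2}\mathsf R\beta^{-1/2}$ is uniformly bounded on $L^2$. Examples are the product of an $\cO(\e)$ function with a multiplier of order zero, and its commutator with a multiplier of order at most one. Using Lemma \ref{lem:str}-ii) and symbolic calculus, the system becomes, in the moving frame,
\[
\mathcal P_\pm z_\pm=O(\beta)z+h_\pm,\qquad
\mathcal P_\pm:=\partial_t+(V-c)\partial_X\pm\im\sqrt{\mathfrak a}\,\Omega(D),\qquad h_\pm:=\sqrt{\mathfrak a}\,h_1\pm T^{1/2}h_2 .
\]

Let $y:=e^{\Lambda\arctan(\e X)}z$, with $\Lambda$ large and $\e$ small depending on $\Lambda$. The weight has logarithmic derivative $\Lambda\beta=o(1)$. Therefore
\begin{equation}\label{conj}
\mathcal P_\pm y_\pm-\Lambda\beta\,\mathsf c_\pm(D)y_\pm=O(\beta)y+e^{\Lambda\arctan(\e X)}h_\pm,\qquad\mathsf c_\pm:=\pm\Omega'-c,
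\end{equation}
and the bound in $O(\beta)$ does not depend on $\Lambda$.

Take the real scalar product of \eqref{conj} with $\mathsf c_\pm(D)y_\pm$. The constant coefficient part of $\mathcal P_\pm$ contributes zero, by periodicity in $t$. The terms $V\partial_X$ and $\im(\sqrt{\mathfrak a}-1)\Omega$ contribute commutators, which are $O(\beta)$. Hence
\begin{equation}\label{mourre}
\Lambda\sum_\pm\|\beta^{1/2}\mathsf c_\pm(D)y_\pm\|^2\le C\|\beta^{1/2}y\|^2+C_\Lambda\|\beta^{-1/2}h\|^2 .
\end{equation}

We have $|\mathsf c_-|\ge c$. Also $|\mathsf c_+|$ is bounded below outside any neighborhood of $k=\pm\kappa$. Let $\chi_1(k)$ be a cut-off to a small such neighborhood, contained in $|k\mp\kappa|\le\xi/8$. Split $\chi_1=\Pi+\chi_1'$, where $\Pi$ is the part near $(n,k)=\pm(1,\kappa)$. On the support of $\chi_1'$ we have $|\omega-\Omega|\gtrsim\langle n\rangle$, and $k$ is bounded. Applying $\chi_1'/(\omega-\Omega)$ to \eqref{conj} gives
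\[
\|\beta^{1/2}\chi_1'y_+\|\le C\Lambda\e\|\beta^{1/2}y\|+C_\Lambda\|\beta^{1/2}h\| .
\]
Moreover $\Pi$ commutes with the weight up to a relative error $O(\Lambda\e)$. Together with \eqref{mourre}, these bounds give
\[
\|\beta^{1/2}y\|\le C(\Lambda^{-1/2}+\Lambda\e)\|\beta^{1/2}y\|+C_\Lambda\big(\|\beta^{-1/2}h\|+\|\beta^{1/2}\Pi z_+\|\big).
\]
We fix $\Lambda$ so as to absorb the first term on the right. The term with $h$ is $\lesssim\Theta$.

Finally, by (P1), $B$ and $\sqrt{\mathfrak a}$ are bounded in the Wiener norm with weight $e^{\sigma|\tau|/2}$, and they have only integer harmonics. Since $\Pi$ is supported in $|\tau|\le\frac18$,
\[
\|\beta^{1/2}\Pi z_+\|\lesssim|\Pi z_+|_W\lesssim|Pv|_W+e^{-\sigma/16}|v|_W\lesssim\Theta .\qedhere
\]
\end{proof}

We recover $v$ from $z$ by multipliers and smooth coefficients, and $z=\cO(\e^\infty)$. Interpolation therefore gives $\|v\|_s\lesssim\e^{-C}\mathcal Z^{63/64}$ for each $s$. Lemma \ref{lem:mor} becomes
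\[
\mathcal Z\lesssim\e^{-C}\big(e^{-\sigma}+e^{-\sigma/32}\mathcal Z^{63/64}+\mathcal Z^{63/32}\big).
\]
The last term is absorbed, because $\mathcal Z=O(\e^\infty)$. If the middle term dominates, then $\mathcal Z\lesssim\e^{-C}e^{-2\sigma}$. In either case, for some fixed $C_1$,
\begin{equation}\label{close}
\mathcal Z\lesssim\e^{-C_1}e^{-\sigma},\qquad g=f_a-f+\cO(e^{-3\sigma/2}).
\end{equation}

\subsection{The resonant identity}

Let $\Phi_0:=\ell\,e^{\im(Y-\theta)}$. It solves $(\omega-k\cA^\top)\Phi_0=0$.

\begin{lem}[\bf Adjoint mode]\label{lem:adj}
For every $m$ there is a smooth function $\Phi$, bounded with all its derivatives, such that $\mathcal L^*\Phi=\cO(\e^m)$ and $\sup|D\Phi-k_*\Phi_0|\lesssim\e$.
\end{lem}

\begin{proof}
Let $\mathfrak B$ be the class of functions $e^{\im Y}F(\e Y,\theta)$ with $F$ uniformly bounded together with all its derivatives. Let $\mathfrak S$ be the subclass in which $F$ is bounded in the Schwartz class.

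Set $\mathcal V:=N'(u_a)^*D$. Once the Fourier modes of the factors $u_a$ are fixed, each term of $\mathcal V$ is a multiplier holomorphic in a strip. Such a multiplier acts on bounded smooth functions with a fixed loss of derivatives. Integrating over those modes and using (P1), we see that $\mathcal V$ maps $\mathfrak B$ into $\e\mathfrak S$. Its part that preserves the parity of $n$ maps $\mathfrak B$ into $\e^2\mathfrak S$.

Let $\psi:=\chi_0((\tau-1)/r_1)$. Then $1-\psi$ maps $\mathfrak S$ into $\cO(\e^\infty)$. Define
\[
\Phi_{j+1}:=(\omega-k\cA^\top)^{-1}\psi\,\mathcal V\Phi_j .
\]
By Lemma \ref{lem:res} the inverse is regular on the support of $\psi$, except for a simple pole at $(-1,1)$. We invert this pole by integrating from $Y=-\infty$, which maps $\mathfrak S$ into $\e^{-1}\mathfrak B$.

If the odd and even parts of $\Phi_j$ have sizes $(\alpha,\alpha')$ in $\mathfrak B$, those of $\Phi_{j+1}$ have sizes $(\e\alpha+\alpha',\ \e\alpha+\e^2\alpha')$. Starting from $(1,0)$ we obtain $(\e,\e)$, $(\e,\e^2)$, $(\e^2,\e^2)$, and so on. Thus $\Phi:=\Phi_0+\dots+\Phi_{2m}$ satisfies $\mathcal L^*\Phi=-\mathcal V\Phi_{2m}+\cO(\e^\infty)=\cO(\e^m)$.
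\end{proof}

\noindent{\it Proof of \eqref{rad}.} Pair \eqref{lineq} with $\Phi$. Express $v$ through $z$ and move the resulting derivatives onto $\mathcal L^*\Phi$. For $m$ large, \eqref{close} gives
\[
|\langle g,D\Phi\rangle|=|\langle v,\mathcal L^*\Phi\rangle|\lesssim\e^{m-1}\mathcal Z\lesssim\e\,e^{-\sigma}.
\]
The $L^1$ norm of $f_a-f$ is $O(\e^{-1/2}e^{-\sigma})$. So replacing $D\Phi$ by $k_*\Phi_0$ costs $O(\e^{1/2}e^{-\sigma})$, and
\[
\Rad f=\Rad f_a+O(\e^{1/2}e^{-\sigma}).
\]
Translations change $\Rad f$ only by a phase. By (P3) we obtain \eqref{rad} along a subsequence of any subsequence, hence along the whole sequence. \qed

\smallskip
\noindent{\it Proof of Theorem \ref{thm1}.} If no $\delta$ works, there is a sequence as in this section with $f=0$. Lemma \ref{lem:nls} gives $\gamma(\kappa_0)>0$. Formula \eqref{rad}, which we have proved for every $n_0$, gives $\cC(\kappa_0)=0$. So $\kappa_0\in\mathcal E$. The zeros of $\cC$ are isolated by the next section. \qed

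\section{Non-degeneracy of $\cC(\kappa)$}\label{s5}

We prove \eqref{limit}. Since $\cC$ is holomorphic on the connected set $\mathcal U\setminus\{\gamma=0\}$, this shows that its zeros are isolated, and it completes the proof of both theorems.

Here $\e=0$, and all products are Volterra convolutions in $(n,\tau)$. The operators $\partial_x=\im k$ and $\partial_t=-\im\omega$ are derivations of this product, so \eqref{WW} and \eqref{mom} hold for $u=\kappa^2U$. For an expression $F$ that is at least quadratic, we write $[F]:=F_{-1}(1)$, which is finite by Lemma \ref{lem:conv}.

\subsection{The limit solution}

At $\kappa=0$, by \eqref{K0}, we have $U=r_0\,(1,1)$. Equation \eqref{trunc} is the Laplace transform in $Y$ of the KdV equation
\begin{equation}\label{kdv}
\partial_tr_0+\partial_x\big(\tfrac34r_0^2+\tfrac16\partial_x^2r_0\big)=0,\qquad\partial_x=\partial_Y+\partial_\theta,\quad\partial_t=\tfrac12\partial_Y+\tfrac16\partial_\theta .
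\end{equation}
Here we use the rescaled derivatives. We choose the branch $a(0)=2\im/3$ of $\sqrt{2/\gamma}$.

\begin{lem}\label{lem:pos}
We have $r_0=\frac43\partial_x^2\log(Y+\cos\theta)$. Moreover
\[
[(\partial_xr_0)^2]=3[r_0^3],\qquad[r_0^3]=-\tfrac{32}{81}\,\im J_1(1).
\]
\end{lem}

\begin{proof}
Let $F:=Y+\cos\theta$ and $p:=\partial_xF=1-\sin\theta$. Then $p''=1-p$ and $p'^2=2p-p^2$. Substitution shows that $F$ solves the bilinear form of \eqref{kdv},
\[
6(FF_{xt}-F_xF_t)+FF_{xxxx}-4F_xF_{xxx}+3F_{xx}^2=0 .
\]
So $\frac43\partial_x^2\log F$ solves \eqref{kdv}. For $\mathrm{Im}\,Y>0$,
\begin{equation}\label{laplace}
F^{-m}=\frac{(-\im)^m}{(m-1)!}\int_0^\infty\tau^{m-1}e^{\im\tau Y}e^{\im\tau\cos\theta}\,d\tau .
\end{equation}
Hence the harmonics of this solution are $\frac43(n+\tau)^2\,\im^nJ_n(\tau)/\tau$. Their leading terms at $\tau=0$ are those of $U^0$, namely $\frac23\im$, $\frac43\tau$ and $-\frac23\tau$ for $|n|=1,0,2$. The corrections are of relative order $\tau$ in the odd part and $\tau^2$ in the even part. So the distance from $U^0$ in $\cX$ is $O(L^{-1/4})$, and uniqueness in Proposition \ref{prop:fix} identifies the solution.

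The quantity $r_0^3-\frac13(\partial_xr_0)^2$ is a conserved density of \eqref{kdv}. At $(n,\tau)=(-1,1)$ the symbol of $\partial_x$ vanishes and that of $\partial_t$ does not. This gives the first identity.

For the second, let $\langle\cdot\rangle$ denote the mean over $\theta$ against $\mathsf E:=e^{\im(\theta+\cos\theta)}$, and let $I_j:=\langle p^j\rangle$. Then $I_0=\im J_1(1)$. Since $\mathsf E'=\im p\,\mathsf E$, integration by parts gives $I_1=0$ and $\im\langle p'p^j\rangle=I_{j+2}/(j+1)$. The vanishing of the mean of $(p^jp'\mathsf E)'$ gives
\[
(2j+1)I_j-(j+1)I_{j+1}+\frac{I_{j+3}}{j+2}=0 .
\]
In particular $I_3=-2I_0$ and $I_6=20I_4-35I_3$. Now $\frac34r_0=p'F^{-1}-p^2F^{-2}$. By \eqref{laplace},
\[
[(\tfrac34r_0)^3]=\Big\langle\frac\im2p'^3-\frac12p'^2p^2-\frac\im8p'p^4+\frac{p^6}{120}\Big\rangle
=-\frac{I_3}2+\frac{I_4}3-\frac{I_6}{60}=\frac{I_3}{12}=-\frac{I_0}6 .\qedhere
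\]
\end{proof}

\subsection{The second order}

Let $\kappa>0$ be small, and set $r:=\frac12(\eta+\sqrt Tw)$ and $l:=\frac12(\eta-\sqrt Tw)$. From \eqref{WW},
\[
(\omega+\Omega)\,l=\tfrac k2\big(Q-\sqrt TH\big).
\]
The factor $k/(\omega+\Omega)$ tends to $\frac12$ pointwise. By Appendix \ref{aB} it is bounded for $n\ne-1$, and it is $O(1/d)$ for $n=-1$. Proposition \ref{prop:fix} and Lemma \ref{lem:conv} then give
\[
\kappa^{-2}r\to r_0,\qquad\kappa^{-4}l\to\tfrac18r_0^2,
\]
in the sense of convergent sequences in the norm $[\cdot]_0$. Each $x$-derivative gains a factor $\kappa$ and a factor $\langle n\rangle$. The latter is absorbed by replacing the weight $e^{|n|}$ with $e^{|n|/2}$. Thus
\[
\eta=r+l,\qquad w=r-l-\tfrac16r_{xx}+O(\kappa^6),
\]
and the terms of weight at least $8$ in Lemma \ref{lem:str}-iii) are $O(\kappa^8)$.

Write $F\equiv F'$ if $[F]-[F']=o(\kappa^6)$. We have $k_*\sim\kappa^3/6$. Hence the $x$-derivative of a quadratic term is $\equiv0$, and $T(k_*)=1+O(\kappa^6)$. It follows that
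\[
\eta w\equiv r^2+\tfrac16r_x^2,\qquad\eta^2\equiv r^2+2rl,\qquad w^2\equiv r^2-2rl+\tfrac13r_x^2,\qquad rl\equiv\tfrac18r^3 .
\]
By \eqref{Cdef} and Lemma \ref{lem:str}-iii),
\begin{equation}\label{first}
\kappa^4a\,\cC=[Q-H]+o(\kappa^6),\qquad Q-H\equiv\tfrac12r^2+\tfrac18r^3+\tfrac12r_x^2 .
\end{equation}

The term $r^2$ is a priori of order $\kappa^4$, and we need it up to $o(\kappa^6)$. Evaluate the exact law \eqref{mom} at the resonance, where $\omega=-k_*\sqrt{T(k_*)}$ and $k_*\ne0$:
\[
0\equiv\eta w+\tfrac12\eta^2+\eta H+R\equiv\eta w+\tfrac12\eta^2+\tfrac12w^2+r^3-\tfrac12r_x^2\equiv2r^2+r^3-\tfrac16r_x^2 .
\]
Thus the order $\kappa^4$ cancels. Substituting in \eqref{first} and using Lemma \ref{lem:pos},
\[
[Q-H]=\Big[-\tfrac18r^3+\tfrac{13}{24}r_x^2\Big]+o(\kappa^6)=\tfrac32[r_0^3]\,\kappa^6+o(\kappa^6)=-\tfrac{16}{27}\,\im J_1(1)\,\kappa^6+o(\kappa^6).
\]
Dividing by $\kappa^4a$, with $a\to2\im/3$, gives \eqref{limit}. Finally $J_1(1)>\frac12-\frac1{16}>0$. \qed

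\appendix

\section{Structure of the nonlinearity}\label{aA}

We prove Lemma \ref{lem:str}. The function $\varphi_x-\im\varphi_y$ is holomorphic, and it extends by reflection to $-2-\eta<y<\eta$. Put
\[
z:=x+\im\eta,\qquad z^*:=x-\im(2+\eta),\qquad F:=w+\im q_x .
\]
For small $\eta$ the doubled domain has height less than $\pi$. The Cauchy--Plemelj formula with kernel $1/\sinh$ gives
\[
F(x)=\frac{z_x(x)}{\pi\im}\left(\int\frac{\overline{F(x')}\,dx'}{\sinh(z^*(x')-z(x))}-\mathrm{p.v.}\!\int\frac{F(x')\,dx'}{\sinh(z(x')-z(x))}\right).
\]
For $\eta=0$ the two operators, including the factor $1/(\pi\im)$, have symbols $e^{(\pi/2-2)k}/\cosh(\pi k/2)$ and $\tanh(\pi k/2)$. Taking imaginary parts,
\begin{equation}\label{cauchy}
m(D)\,Q_x=\mathsf R_1(\eta)w+\mathsf R_2(\eta)q_x,\qquad m(k):=1+\frac{\cosh((2-\pi/2)k)}{\cosh(\pi k/2)} .
\end{equation}
The kernels of $\mathsf R_1$ and $\mathsf R_2$ are real and imaginary parts of the differences between the kernels above and the flat ones. The diagonal singularities cancel in these differences. So the kernels are smooth, and they are bounded with their derivatives by $Ce^{-|x-x'|}$ times derivatives of $\eta$ between $x$ and $x'$. Since $1/m-1$ has a smooth, exponentially decaying kernel, solving \eqref{cauchy} for $Q_x$ by a Neumann series proves ii).

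For i), expand the kernels in powers of $\eta$. Apart from the factor $z_x$, the singular integral produces the symbols
\[
\mathrm{p.v.}\!\int e^{\im ks}\prod_{i=1}^j(e^{\im k_is}-1)\,\frac{\csch^{(j)}(s)}{j!}\,ds,\qquad
\frac{\csch^{(j)}(s)}{j!}=\frac{(-1)^j}{s^{j+1}}\mathbf 1_{|s|<1}+O(C^je^{-|s|}).
\]
Write $(e^{\im k_is}-1)/s=\im k_i\int_0^1e^{\im k_is\lambda}d\lambda$, and note that $\mathrm{p.v.}\int_{-1}^1e^{\im ks}ds/s$ is bounded in a strip. Thus these symbols are holomorphic and bounded by $C^j\prod\langle k_i\rangle$ when the sum of the moduli of the imaginary parts is less than $\frac12$. Rotating the path to $e^{-\im\vartheta}\bR$ extends the bound to $\mathcal D_{j+1}$. The reflected integral is regular and satisfies the same bound.

On $\mathcal D_1$ the function $1/m$ is bounded and $|T(k)|$ is comparable to $\langle k\rangle^{-1}$. The Neumann series for \eqref{cauchy} therefore gives $Q_x$ symbols bounded by $C^j$ in terms of $u=(T^{-1}\eta,w)$. The same follows for $H$. The symmetrized symbols of $Q_x$ vanish when $\sum k_i=0$, because $\int Q_x\,dx=0$. By the maximum principle we may divide them by $\sum k_i$, after decreasing $\delta_0$. This proves the bound for $T^{-1}Q$. The symbols are real and even because $N$ is real and commutes with the reflection $x\mapsto-x$.

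With $(V,B)$ the surface velocity, the Cauchy--Riemann equations give $R_x=\frac12\eta_x(V^2-B^2)-VB$. Moreover
\[
w=V+B\eta_x,\qquad q_x=V\eta_x-B,\qquad H=\tfrac12(V^2-B^2)+VB\eta_x .
\]
These give $R_x=q_xw-H\eta_x$. Dividing by $\sum k_i$ as before bounds the symbols of $R$.

For iii), the quadratic part of $Q$ is $\eta w+T\partial_x(\eta\,\partial_xTw)$, see \cite{CS}. The quadratic part of $R$ is computed on the flat strip, where
\[
\varphi_x=w+\tfrac12\big(1-(1+y)^2\big)w_{xx}+\dots,\qquad\varphi_y=-(1+y)w_x+\dots
\]
The values of the higher symbols at zero are given by constant states, for which $q=(1+\eta)w$ and $R=\frac12(1+\eta)w^2$. Since the symbols are even, all remaining terms have weight at least $8$. The formula for $H$ follows from \eqref{WW}. \qed

\section{Spectral collisions}\label{aB}

We prove Lemma \ref{lem:res}. By the symmetry $(n,\tau)\mapsto(-n,-\tau)$ it is enough to consider $0\le\tau\le1$. First let $\e=0$ and $\kappa>0$. The odd function $\lambda(k):=\Omega(k)-ck$ is strictly concave for $k>0$, with maximum $\nu_\kappa$ at $k=\kappa$. We have $\omega-\Omega=n\nu_\kappa-\lambda(k)$, and there are four cases.
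\begin{itemize}
\item For $n\ge1$ we have $k\geq\kappa$, and the only zero is the double one at $(n,\tau)=(1,0)$.
\item For $n=0$ we have $\Omega(\xi)>\Omega(\kappa)=c\kappa+\nu_\kappa>c\xi$. By concavity $\lambda(k)/k>0$ on $[0,\xi]$.
\item For $n=-1$ we have $-\kappa\le k\le k_*<\kappa$, and the only zero is the double one at $\tau=0$.
\item For $n\le-2$ we have $k<0$, so $\lambda(k)\ge-\nu_\kappa>n\nu_\kappa$.
\end{itemize}
For $n\ne-1$, the numbers $\omega$ and $k$ have the same sign, so $|\omega+\Omega|\ge c|k|$. For $n=-1$,
\[
|\omega+\Omega|=|c(k-k_*)+\Omega(k)-\Omega(k_*)|\ge c\,\xi(1-\tau).
\]
For large $|n|$ we have $|\omega|\approx|k|\approx|n|$ and $\Omega(k)=O(|n|^{1/2})$. So \eqref{K} is bounded uniformly in $n$, except at the zeros just listed. This persists for $\e$ small, for $\tau$ slightly beyond $1$, and for $\kappa$ slightly complex.

Near $(n,\tau)=(1,0)$,
\[
\omega-\Omega=b\xi^2\big(\rho^2+b_3\tau^3+O(\tau^4)\big),\qquad
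\frac1{\omega-\Omega}=\frac{1-b_3\tau^3\rho^{-2}+O(\tau^2)}{b\xi^2\rho^2}.
\]
Together with the Taylor expansion of $k\Pi_+(k)$, this gives the decomposition of $\bK_{\pm1}$ and the bounds on its derivatives.

In regime (III) we have $\Omega(k)=k-k^3/6+O(k^5)$ and $\xi=\kappa+O(\kappa^3)$. For fixed $n$, with $\tilde k:=n+\tau$,
\[
6\kappa^{-3}(\omega-\Omega)\to\tilde k^3-3\tilde k+2n=(n+\tau)^3-n-3\tau ,
\]
and the convergence is that of analytic functions of $\tau$. The limit equals $\tau^2(\tau\pm3)$ for $n=\pm1$ and $\tau(\tau^2-3)$ for $n=0$. It does not vanish for $|n|\ge2$. For large $|n|$,
\[
\omega-\Omega=k-\Omega(k)+O(\kappa^2|k|),\qquad|k-\Omega(k)|\gtrsim|k|\min(k^2,1),
\]
so $|\omega-\Omega|\gtrsim\kappa^2|k|$. The bounds on $\omega+\Omega$ above are uniform in $\kappa$. Hence the estimates for $\bK=\kappa^2K$ are uniform as $\kappa\to0$, and its pointwise limit is \eqref{K0}. The symbols of $\bN_j$ are those of $N_j$ times $\kappa^{2j-4}$, so the limit of $\bN$ follows from Lemma \ref{lem:str}. \qed

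\end{document}
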